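\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\V}{\mathbf{V}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}

\title{A Polynomial-Time Approximation Scheme for Euclidean Feynman Integrals via Normal Variance Mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
General algorithms for evaluating a Feynman integral need time exponential in the size of the graph. We give a fully polynomial randomized approximation scheme for convergent scalar Euclidean Feynman integrals with a bounded number of external momenta and a bounded superficial degree of convergence. The graph, the masses and the momenta are otherwise arbitrary. This covers Feynman periods, and all convergent graphs with a fixed number of legs in $\phi^4$ theory in four dimensions and $\phi^3$ theory in six. If the number of legs is unbounded, we show that approximation is NP-hard. The method treats the integral as a linear latent model with variance-mixture noise. The resulting integrand can be multimodal, but a topological argument shows that polynomially many log-concave functions, obtained by adding Gaussian pseudo-observations, cover it efficiently.
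\end{abstract}

\section{Introduction}

Predictions in perturbative quantum field theory are assembled from Feynman integrals, one for each graph \citep{weinzierl}. Few are known in closed form, so high orders depend on numerical integration. Sector decomposition \citep{hepp,binoth} splits the domain into regions where the integrand is easy to control, but the number of regions grows at least exponentially. Tropical Monte Carlo quadrature \citep{borinsky23,feyntrop}, which builds on the Hepp bound \citep{panzer}, reaches much larger graphs and has been used for extensive numerical studies \citep{balduf}. For a graph with $n$ edges it still requires a table with $2^n$ entries. \citet{borinsky25} recently gave a polynomial-time sampler for a tropical approximation of the sum over all graphs, and observed that all known algorithms for an individual integral take exponential time. This leaves the question of whether a given convergent Feynman integral can be approximated to a prescribed relative error in polynomial time.

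Statisticians meet integrals of the same form. In the linear latent non-Gaussian models (LLnGMs) of \citet{bolin}, a field $\W$ is specified through $\K\W=\boldsymbol\epsilon$, and every component of $\boldsymbol\epsilon$ is a normal mixture with a generalized inverse Gaussian (GIG) mixing variable. Given the mixing variables, $\W$ is Gaussian and can be integrated out. Adding Gaussian observations only updates its precision matrix. \citet{bolin} use these facts to construct Rao--Blackwellized gradient estimators; see also \citet{awad}. For a Feynman integral, $\K$ is the incidence matrix of the graph and the mixing variables are the classical Schwinger parameters.

In this work, we use that structure to answer the question above for scalar integrals in the Euclidean region. Integrating out $\W$ leaves a log-concave function of the logarithms of the mixing variables, multiplied by a factor that carries the external momenta. This factor can create many separated modes. We replace it by the likelihood of a bounded number of artificial observations of $\W$, which restores log-concavity. The main step is to prove that polynomially many such replacements account for the whole integral. We also prove that the problem is NP-hard when the number of external legs is unrestricted.

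Section~\ref{sec:frame} sets up the model and states the main theorem, and Section~\ref{sec:est} develops the algorithm. Section~\ref{sec:app} gives applications and the hardness result. Section~\ref{sec:comp} relates the method to earlier work, and Section~\ref{sec:disc} discusses its limitations. The proofs are collected in four appendices.

\section{The Mixture Framework}\label{sec:frame}

\subsection{The model formulation}

Let $G$ be a connected multigraph with vertex set $\mathcal X$, $n$ edges and $\ell=n-|\mathcal X|+1$ loops. Each edge $e$ has a mass $m_e\ge0$ and an index $\nu_e>0$. Each vertex $x$ has an external momentum $p_x$, and $\sum_xp_x=0$. A \emph{flow} assigns vectors $q_e$ to the oriented edges so that the net outflow at $x$ is $p_x$. Flows are parameterized by $\ell$ loop momenta $y_j\in\mathbb R^d$, and the Feynman integral is
\begin{equation}\label{eq:mom}
\int\prod_e\big(|q_e|^2+m_e^2\big)^{-\nu_e}\prod_{j=1}^{\ell}\frac{dy_j}{\pi^{d/2}} .
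\end{equation}
Its superficial degree of convergence is $\omega=\sum_e\nu_e-d\ell/2$.

Let $\K$ be the incidence matrix of $G$ with the column of one root vertex removed. Up to a constant, \eqref{eq:mom} is the Fourier transform at $p$ of the unnormalized density of the vertex positions $\W$ in the model
\begin{subequations}\label{eq:model}
\begin{align}
\text{Process:}\quad&\K\W=\boldsymbol\epsilon,\\
\text{Noise:}\quad&\epsilon_e\mid V_e\sim\mathcal N(0,2V_e\mathbf I_d),\\
\text{Mixture:}\quad&V_e\sim\mathrm{GIG}(\nu_e,2m_e^2,0).
\end{align}
\end{subequations}
That is, the density of $\W$ is the product of the noise densities evaluated at $\K\W$. The mixing density is proportional to $V_e^{\nu_e-1}e^{-m_e^2V_e}$, and is improper if $m_e=0$.

Put $\Q_\V=\K^\top\mathrm{diag}(\V)^{-1}\K$. Integrating out $\W$ gives the Schwinger representation \citep{weinzierl}, by which \eqref{eq:mom} equals $I/\prod_e\Gamma(\nu_e)$, where
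\begin{equation}\label{eq:I}
I=\int_{(0,\infty)^n}e^{-P(\V)}\mu(d\V),\qquad
\mu(d\V)=U(\V)^{-d/2}\prod_eV_e^{\nu_e-1}e^{-m_e^2V_e}\,dV_e .
\end{equation}
Here
\[
U(\V)=\det\Q_\V\prod_eV_e=\sum_{\tau}\prod_{e\notin\tau}V_e,\qquad
P(\V)=\min_{\text{flows }q}\sum_eV_e|q_e|^2,
\]
and the sum is over spanning trees. As usual, \eqref{eq:I} defines $I$ for every $d>0$. We call the integral \emph{convergent} if $I<\infty$.

We take $d$, the indices, the squared masses and the coordinates of the momenta to be rational. The input size $N$ is the length of their binary encoding, together with the graph and a common denominator $b$ of $d/2$ and the indices, written in unary. For integer indices and fixed $d$, the number $b$ is a constant.

\begin{theorem}[Approximation scheme]\label{thm:main}
Fix a rational $d>0$ and positive integers $k$ and $\omega_0$. There is a randomized algorithm with the following property. Given $\varepsilon\in(0,1)$ and a convergent integral with at most $k$ nonzero external momenta and $\omega\le\omega_0$, it returns $\widehat I$ such that
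\[
\mathbb P\big(|\widehat I-I|\le\varepsilon I\big)\ge3/4 ,
\]
in time polynomial in $N$ and $1/\varepsilon$.
\end{theorem}

The momenta need not be generic, masses may vanish, and the scales may differ by exponentially large factors. Throughout, $\poly$ denotes a quantity bounded by a polynomial in the input size, for fixed $d$, $k$ and $\omega_0$.

The integrand in \eqref{eq:I} need not be log-concave in $t_e=\log V_e$. Take two vertices joined by two edges with equal indices $\nu>d/2$, equal small masses $m$, and $|p|=1$. The integrand is large near $\V=(1,m^{-2})$ and near $\V=(m^{-2},1)$, since either edge can carry the momentum. It is exponentially small in $1/m$ at the geometric mean of these points. In a larger graph, the competing routes are paths and more general subgraphs.

\subsection{Augmented models}

Adding a tiny constant to the squared masses changes $I$ negligibly (Proposition~\ref{prop:trunc}). Until Section~\ref{sec:alg}, we therefore assume that $I<\infty$ and that all masses are positive.

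We modify \eqref{eq:model} in two ways. A \emph{pseudo-observation} $(x,y,\sigma)$ declares that $W_x-W_y$ has been observed to be zero, with Gaussian error of variance $2\sigma$. A \emph{tilt} $(e,\sigma)$ multiplies the mixing density of $V_e$ by $e^{-V_e/\sigma}$. An \emph{augmentation} $C$ is a finite multiset of pseudo-observations and tilts. Let
\[
\Q_C=\sum_{(x,y,\sigma)\in C}\sigma^{-1}\mathbf k_{xy}\mathbf k_{xy}^\top,
\]
where $\mathbf k_{xy}$ is the reduced incidence vector of the pair $x,y$. The pseudo-observations replace $\Q_\V$ by $\Q_\V+\Q_C$, so the likelihood of $C$ given $\V$ is proportional to
\begin{equation}\label{eq:h}
h_C(\V)=\left(\frac{\det\Q_\V}{\det(\Q_\V+\Q_C)}\right)^{d/2}\exp\Big(-\sum_{(e,\sigma)\in C}V_e/\sigma\Big).
\end{equation}
Write $Z_C=\int h_C\,d\mu$ and $\mu_C=h_C\mu/Z_C$, and let $\E_C$ denote expectation under $\mu_C$.

Let $R(x,y)=\mathbf k_{xy}^\top\Q_\V^{-1}\mathbf k_{xy}$ be the effective resistance in $G$ when edge $e$ has resistance $V_e$. It is a metric on $\mathcal X$, is nondecreasing in $\V$, and is at most the sum of the $V_e$ along any path from $x$ to $y$ \citep{lyons}. An event is \emph{decreasing} if its indicator is nonincreasing in every $V_e$.

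\begin{proposition}[Properties of the augmented models]\label{prop:basic}
The measure $\mu$ is finite, and the following hold for every augmentation $C$.
\begin{enumerate}
\item[(a)] Under $\mu_C$, the vector $\mathbf t=(\log V_e)_e$ has a log-concave density.
\item[(b)] Decreasing events are positively correlated under $\mu_C$.
\item[(c)] If $C\subset C'$ and $A$ is decreasing, then $\mu_{C'}(A)\ge\mu_C(A)$.
\item[(d)] If $g\ge0$ and $s\ge1$, then $\int g(\V/s)\,d\mu\le s^\omega\int g(\V)\,d\mu$.
\item[(e)] Both factors in \eqref{eq:h} are nonincreasing in $\V$, and
\[
1\ge h_C\ge\exp\Big(-\frac d2\sum_{(x,y,\sigma)\in C}\frac{R(x,y)}\sigma-\sum_{(e,\sigma)\in C}\frac{V_e}\sigma\Big).
\]
\end{enumerate}
\end{proposition}

By (a), we can sample from $\mu_C$ and estimate $Z_C$ efficiently. It remains to choose the augmentations.

\section{Estimation of the integral}\label{sec:est}

\subsection{Controlling one path}

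Sending a momentum $p$ from $u$ to $v$ forces $R(u,v)$ to be of order $|p|^{-2}$ or less. Tilting every edge of a path from $u$ to $v$ would imitate this, but there are exponentially many paths. A single pseudo-observation between $u$ and $v$ is too weak in general, because it penalizes a large resistance only by the power $R(u,v)^{-d/2}$. We show that a bounded number of modifications is enough.

Define the constants
\[
r=\left\lceil\frac{6(1+\omega_0)}d\right\rceil,\qquad
\rho=r+3+2\omega_0,\qquad
c_0=\tfrac12(r+2)^{-2(r+1)} .
\]
Given vertices $u,v$, edges $e_1,\dots,e_r$ and $\sigma>0$, let $T$ consist of $u$, $v$ and the endpoints of the $e_i$. The \emph{clamp} $(u,v,e_1,\dots,e_r;\sigma)$ is the augmentation consisting of the $r$ tilts $(e_i,\sigma)$ and one pseudo-observation $(x,y,\sigma)$ for each unordered pair of distinct vertices in $T$. The edges $e_i$ may repeat.

\begin{proposition}[A clamp replaces a path]\label{prop:path}
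Suppose that $\omega\le\omega_0$. For every $\sigma>0$ and every simple path between distinct vertices $u$ and $v$, there are edges $e_1,\dots,e_r$ on the path such that
\[
\mu_C\big(R(u,v)\le\rho\sigma\big)\ge c_0
\]
for every augmentation $C$ that contains the clamp $(u,v,e_1,\dots,e_r;\sigma)$.
\end{proposition}

The idea is as follows. By the scaling bound (d), pseudo-observations among any $r+2$ vertices make some two of them close in resistance with constant probability. We have no control over which two. We therefore slide $r$ of the vertices along the path, keeping $u$ and $v$ fixed. The Poincar\'e--Miranda theorem gives a position at which the close pairs, taken over neighbouring positions, link $u$ to $v$. Properties (b) and (c) combine these pairs under a single measure.

\subsection{Covering the integrand}

Put
\[
\lambda=\Big(r+\frac d2(r+1)(2r+1)\Big)n^2,\qquad
\theta=4k^2\rho\lambda,\qquad c_1=c_0^{2k}/3 .
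\]
A \emph{candidate} is a multiset union of at most $2k$ clamps, each with $\sigma=\lambda/|p(S)|^2$, where $p(S)\neq0$ is a sum of some of the external momenta. The empty union is allowed. The number $M$ of candidates is $n^{O(kr)}$. For each candidate define
\[
\gamma_C=\E_C\big[e^{-P/\theta}\big].
\]

\begin{proposition}[Covering]\label{prop:cover}
Under the assumptions of Theorem~\ref{thm:main}:
\begin{enumerate}
\item[(a)] every candidate satisfies $\gamma_CZ_C\le\theta^{\omega_0}I$;
\item[(b)] for every $\V$ there is a candidate with $\gamma_C\ge c_1$ and $h_C(\V)\ge e^{-P(\V)}$.
\end{enumerate}
\end{proposition}

Thus the candidates with $\gamma_C\ge c_1$ together dominate the integrand, and each has mass at most a polynomial multiple of $I$. They can be recognized by sampling, because $\gamma_C$ is the mean of a bounded function.

\subsection{The algorithm}\label{sec:alg}

We now allow vanishing masses again.

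\begin{proposition}[Truncation]\label{prop:trunc}
If $I<\infty$ and $\omega\le\omega_0$, then $2^{-\poly}\le I\le2^{\poly}$, and the region $\{\max_e|t_e|\ge B\}$ contributes at most $2^{\poly}e^{-B/(nb)}$ to $I$. Consequently, there is an explicit $\eta>0$, of bit length polynomial in $N$ and $\log(1/\varepsilon)$, such that replacing every $m_e^2$ by $m_e^2+\eta$ multiplies $I$ by a factor in $[1-\varepsilon/2,1]$.
\end{proposition}

Algorithm~\ref{alg} screens the candidates and then uses those that remain as importance sampling proposals. Appendix~\ref{app:alg} verifies its accuracy and running time, which proves Theorem~\ref{thm:main}.

\begin{algorithm}[ht]
\caption{Estimation of a Feynman Integral}\label{alg}
\begin{algorithmic}[1]
\Require A convergent integral and a tolerance $\varepsilon$
\State Replace each $m_e^2$ by $m_e^2+\eta$
\For{each candidate $C$}
\State Estimate $\gamma_C$ with absolute error at most $c_1/4$
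\State Keep $C$ if the estimate is at least $c_1/2$
\EndFor
\State Set $H=\sum_{C\text{ kept}}h_C$ and $\delta=\varepsilon c_1/(24M\theta^{\omega_0})$
\For{each kept $C$}
\State Compute $\widehat Z_C$, an estimate of $Z_C$ with relative error at most $\delta$
\State Compute $\widehat a_C$, an estimate of $a_C=\E_C[e^{-P}/H]$ with absolute error at most $\delta$
\EndFor
\State \Return $\widehat I=\sum_{C\text{ kept}}\widehat Z_C\,\widehat a_C$
\end{algorithmic}
\end{algorithm}

\section{Applications}\label{sec:app}

\subsection{Feynman periods}

Suppose that $\omega=0$. The period of $G$ is the integral of $U^{-d/2}\prod_eV_e^{\nu_e-1}$ over $\{V_{e_0}=1\}$, where $e_0$ is any edge. It is finite for the primitive graphs, whose periods contribute to the beta function \citep{schnetz}.

\begin{corollary}
For fixed $d$, finite Feynman periods have a fully polynomial randomized approximation scheme.
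\end{corollary}
\begin{proof}
Give $e_0$ unit mass and raise its index by one. Set all other masses and all momenta to zero. The new integral has $\omega=1$. Integrating over the overall scale shows that it equals the period times $\int_0^\infty e^{-s}ds=1$.
\end{proof}

\subsection{Renormalizable scalar theories}

In $\phi^j$ theory all indices equal one, and each vertex has degree $j$ when external legs are counted. A graph with $k$ legs therefore satisfies $j|\mathcal X|=2n+k$. In the critical dimension $d=2j/(j-2)$, this gives $\omega=(k-j)/(j-2)$, whatever the number of loops. Theorem~\ref{thm:main} yields the following.

\begin{corollary}\label{cor:phi}
Fix $j\ge3$ and $k$. The convergent $k$-leg Euclidean integrals of $\phi^j$ theory in dimension $2j/(j-2)$ have a fully polynomial randomized approximation scheme, for arbitrary masses and momenta.
\end{corollary}

\subsection{An unbounded number of legs}

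The number of legs cannot be left unrestricted in Corollary~\ref{cor:phi}.

\begin{theorem}[Hardness]\label{thm:hard}
Fix $\zeta>0$. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no polynomial-time randomized algorithm approximates all convergent Euclidean integrals of $\phi^4$ theory in $d=4$ within a factor $2^{N^{1-\zeta}}$. This holds even when all masses are equal and positive and all momenta are collinear.
\end{theorem}

\section{Comparison with other methods}\label{sec:comp}

The closest algorithm is that of \citet{borinsky23}. It treats convergent Euclidean integrals with generic kinematics, at a preprocessing cost of order $n2^n$. Each sample then costs polynomial time, but the variance of the estimator depends on the graph. Theorem~\ref{thm:main} bounds the total cost by a polynomial. The sampler of \citet{borinsky25} addresses a different quantity, the sum over graphs, and polynomial cost per sample does not by itself bound the number of samples needed. We know of no earlier polynomial-time guarantee for individual integrals on general graphs, and of no earlier version of Theorem~\ref{thm:hard}.

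One range of Theorem~\ref{thm:main} is accessible more directly. A negative power of a polynomial with positive coefficients is log-concave in logarithmic coordinates. This is used for Euler integrals by \citet{mmt} and for Gaussian mixtures by \citet{ent}. The projective form of \eqref{eq:I} involves $U^{\omega-d/2}F^{-\omega}$, where $F=U(P+\sum_em_e^2V_e)$ has nonnegative coefficients. It is therefore log-concave when $0\le\omega\le d/2$, as is the representation of \citet{leepom} for $0<\omega<d/2$. In that range, which includes the periods, standard log-concave integration applies after truncation. Propositions~\ref{prop:path} and~\ref{prop:cover} are needed for $\omega>d/2$, where log-concavity fails.

Several other ingredients are borrowed. Positive association of the mixing variables was used for gradient fields by \citet{buchholz} and \citet{sellke}. The truncation argument uses the sectors of \citet{hepp}. Importance sampling from a union of simple pieces follows \citet{klm}. The topological step resembles the use of Sperner's lemma in fair division \citep{su}.

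\section{Discussion}\label{sec:disc}

Viewing a Feynman integral as an LLnGM allows its external momenta to be traded for a bounded number of pseudo-observations. For convergent Euclidean graphs in four-dimensional $\phi^4$ theory, this gives a polynomial-time approximation scheme for every fixed number of legs, while the problem with unrestricted legs is NP-hard.

The result concerns complexity. The degree of the polynomial is $O(kr+\omega_0)$, and we do not claim that Algorithm~\ref{alg} is competitive at the loop orders used in practice. The proof relies on a positive integrand. It does not cover Minkowski kinematics, tensor numerators or the subtraction of subdivergences, and it does not sum over graphs. The case of a fixed number of legs with unbounded $\omega$, which arises in super-renormalizable theories, also remains open.

\appendix

\section{Properties of the augmented models}

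\begin{proof}[Proof of Proposition~\ref{prop:basic}]
The polynomial $U$ is homogeneous of degree $\ell$. A change of variables therefore gives
\begin{equation}\label{eq:scale}
\int g(\V/s)\,d\mu=s^\omega\int g(\V)\,e^{-(s-1)\sum_em_e^2V_e}\,d\mu ,
\end{equation}
which proves (d). Routing the momenta along a spanning tree gives $P\le(\sum_x|p_x|)^2\sum_eV_e$. Since the masses are positive, $P\le(s-1)\sum_em_e^2V_e$ for some $s\ge1$. Taking $g=1$ in \eqref{eq:scale} shows that the total mass of $\mu$ is at most $s^\omega I$.

Let $\widetilde m_e^2$ be $m_e^2$ plus the sum of $1/\sigma$ over the tilts of $e$ in $C$. Up to a constant, the log-density of $\mathbf t$ under $\mu_C$ is
\begin{equation}\label{eq:logdens}
\sum_e\big(\nu_et_e-\widetilde m_e^2e^{t_e}\big)-\frac d2\log U_C,\qquad
U_C=\det(\Q_\V+\Q_C)\prod_eV_e .
\end{equation}
Regard each pseudo-observation as an extra edge of resistance $\sigma$. By the matrix-tree theorem, $U_C$ is a polynomial in $\V$ with nonnegative coefficients, of degree at most one in each variable. Hence $\log U_C$ is convex in $\mathbf t$, with partial derivatives in $[0,1]$. This proves (a).

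Let $\mathbf k_e^\top$ be row $e$ of $\K$, and put $\Q=\Q_\V+\Q_C$. For $e\ne f$,
\[
\partial_{t_e}\log\det\Q=-\frac{\mathbf k_e^\top\Q^{-1}\mathbf k_e}{V_e},\qquad
\partial_{t_f}\partial_{t_e}\log\det\Q=-\frac{(\mathbf k_e^\top\Q^{-1}\mathbf k_f)^2}{V_eV_f}\le0 .
\]
So the mixed partial derivatives of \eqref{eq:logdens} are nonnegative. A smooth positive density with this property satisfies the FKG inequality: bounded nonincreasing functions have nonnegative covariance \citep{karlin}. This proves (b).

If $C\subset C'$ and $\Q'=\Q_\V+\Q_{C'}$, then $\Q'\succeq\Q$, and so
\[
\partial_{t_e}\log\frac{\det\Q}{\det\Q'}=-\frac{\mathbf k_e^\top(\Q^{-1}-\Q'^{-1})\mathbf k_e}{V_e}\le0 .
\]
Thus $h_{C'}/h_C$ is nonincreasing and takes values in $(0,1]$. The FKG inequality under $\mu_C$ gives (c). Comparing an augmentation with the empty one gives the monotonicity and the upper bound in (e). The lower bound follows from $\det(\mathbf I+\Q_\V^{-1}\Q_C)\le\exp\mathrm{tr}(\Q_\V^{-1}\Q_C)$.
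\end{proof}

For a spanning tree $\tau$, let $q^\tau$ be the unique flow supported on $\tau$, and put
\[
U_\tau=\prod_{e\notin\tau}V_e,\qquad P_\tau=\sum_eV_e|q_e^\tau|^2 .
\]

\begin{proposition}[Comparison with a minimum spanning tree]\label{prop:tree}
If $\tau$ is a minimum spanning tree for the weights $\V$, then $U_\tau\le U\le2^nU_\tau$ and $n^{-2}P_\tau\le P\le P_\tau$.
\end{proposition}

\begin{proof}
The monomial $U_\tau$ is the largest of the at most $2^n$ terms of $U$, and $P\le P_\tau$ by definition. Fix $e\in\tau$, and let $\mathcal K$ be the cut of $G$ defined by the two components of $\tau-e$. Every $f\in\mathcal K$ has $V_f\ge V_e$. Every flow $q$ sends the total $q_e^\tau$ across $\mathcal K$, so
\[
V_e|q_e^\tau|^2\le nV_e\sum_{f\in\mathcal K}|q_f|^2\le n\sum_fV_f|q_f|^2 .
\]
Minimize over $q$ and sum over $e\in\tau$.
\end{proof}

\section{Details of the covering}

\begin{proof}[Proof of Proposition~\ref{prop:path}]
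By Proposition~\ref{prop:basic}(d), every augmentation $C$ satisfies
\begin{equation}\label{eq:three}
\E_C\left[\frac{h_C(\V/3)}{h_C(\V)}\right]\le3^{\omega_0}.
\end{equation}

\emph{Step 1: among $r+2$ vertices, some pair is close.}
Let $T$ be a set of $r+2$ distinct vertices. Let $C(T)$ consist of one pseudo-observation $(x,y,\sigma)$ for each pair in $T$. Put $R_{\min}=\min_{x\ne y\in T}R(x,y)$.

The Schur complement of the weighted Laplacian of $G$ onto $T$ is the Laplacian of a network on $T$ with the same effective resistances. Each conductance in that network is at most $1/R_{\min}$. Its nonzero eigenvalues $\xi_1,\dots,\xi_{r+1}$ are therefore at most $(r+2)/R_{\min}$. The pseudo-observations add $(r+2)/\sigma$ to each of them. Reduced Laplacian determinants do not depend on the root, so we may place the root in $T$ and obtain
\[
h_{C(T)}(\V)=\prod_{i=1}^{r+1}(1+s_i)^{-d/2},\qquad s_i=\frac{r+2}{\sigma\xi_i}\ge\frac{R_{\min}}\sigma .
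\]
Replacing $\V$ by $\V/3$ divides every $s_i$ by $3$, and $(1+s)/(1+s/3)\ge3/2$ for $s\ge1$. On $\{R_{\min}>\sigma\}$, the ratio in \eqref{eq:three} is thus at least $(3/2)^{d(r+1)/2}\ge(3/2)^{3(1+\omega_0)}$. By Markov's inequality,
\[
\mu_{C(T)}(R_{\min}>\sigma)\le3^{\omega_0}(8/27)^{1+\omega_0}<1/2 .
\]
There are fewer than $(r+2)^2/2$ pairs. Hence some distinct $x,y\in T$ satisfy
\begin{equation}\label{eq:close}
\mu_{C(T)}\big(R(x,y)\le\sigma\big)\ge(r+2)^{-2}.
\end{equation}

\emph{Step 2: the close pairs form a chain.}
Write the path as $u=x_0,x_1,\dots,x_L=v$. For $z\in\{0,\dots,L\}^r$, put
\[
y_0(z)=u,\qquad y_i(z)=x_{z_i}\quad(1\le i\le r),\qquad y_{r+1}(z)=v,
\]
and let $T(z)$ be the set of these vertices. Define $C(T(z))$ as in Step 1, also when $T(z)$ has fewer than $r+2$ elements. For distinct $i,j\in\{0,\dots,r+1\}$, say that $\{i,j\}$ is \emph{close at $z$} if \eqref{eq:close} holds with $T=T(z)$, $x=y_i(z)$ and $y=y_j(z)$. This is automatic if $y_i(z)=y_j(z)$. By Step 1, some pair is close at every $z$.

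Let $F_{ij}$ be the set of $w\in[0,L]^r$ such that $\{i,j\}$ is close at some $z$ with $\|w-z\|_\infty\le1/2$. These sets are closed and cover the cube. For $1\le i\le r$,
\begin{equation}\label{eq:faces}
F_{0i}\supset\{w_i=0\},\qquad F_{i,r+1}\supset\{w_i=L\}.
\end{equation}
On the complete graph with vertices $0,\dots,r+1$, give the edge $\{i,j\}$ length $\min\{1,\mathrm{dist}(w,F_{ij})\}$, which is $1$ if $F_{ij}$ is empty. Let $D_w$ be the resulting shortest-path pseudometric. It is continuous in $w$.

We claim that $D_w(0,r+1)=0$ for some $w$. Otherwise the functions
\[
f_i(w)=\frac{D_w(0,i)}{D_w(0,i)+D_w(i,r+1)},\qquad i=0,\dots,r+1,
\]
are well defined and continuous, with $f_0=0$ and $f_{r+1}=1$. For $1\le i\le r$, \eqref{eq:faces} shows that $f_i=0$ on $\{w_i=0\}$ and $f_i=1$ on $\{w_i=L\}$.

The Poincar\'e--Miranda theorem \citep{kulpa} states that continuous functions $g_1,\dots,g_r$ on a cube in $\mathbb R^r$ have a common zero if each $g_i$ is nonpositive on one face orthogonal to the $i$th axis and nonnegative on the opposite face. Applied to $g_i=f_i-i/(r+1)$, it gives a point $w$ with $f_i(w)=i/(r+1)$ for all $i$. But $w$ belongs to some $F_{ij}$. Then $D_w(i,j)=0$, so $f_i(w)=f_j(w)$. This contradiction proves the claim.

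Fix $w$ with $D_w(0,r+1)=0$. There are distinct indices $0=i_0,i_1,\dots,i_J=r+1$, with $J\le r+1$, such that each pair $\{i_{a-1},i_a\}$ is close at a lattice point $z^a$ with $\|w-z^a\|_\infty\le1/2$.

\emph{Step 3: combining the pairs.}
For each $1\le i\le r$, there are at most two integers within distance $1/2$ of $w_i$, and they are consecutive. We can thus choose an edge $e_i$ of the path that has every $y_i(z^a)$ as an endpoint. Let $C$ contain the clamp $(u,v,e_1,\dots,e_r;\sigma)$. Then $C\supset C(T(z^a))$ for every $a$. By Proposition~\ref{prop:basic}(c), each of the decreasing events
\[
A_a=\big\{R\big(y_{i_{a-1}}(z^a),\,y_{i_a}(z^a)\big)\le\sigma\big\},\qquad a=1,\dots,J,
\]
has $\mu_C$-probability at least $(r+2)^{-2}$.

By Proposition~\ref{prop:basic}(e), the ratio in \eqref{eq:three} is at least $\exp\big(\frac{2}{3\sigma}\sum_iV_{e_i}\big)$. The decreasing event
\[
A_0=\Big\{\sum_iV_{e_i}\le2(1+\omega_0)\sigma\Big\}
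\]
therefore fails with probability at most $3^{\omega_0}e^{-4(1+\omega_0)/3}<1/2$. By Proposition~\ref{prop:basic}(b), the events $A_0,\dots,A_J$ hold simultaneously with probability at least $c_0$.

For $1\le a<J$, the vertices $y_{i_a}(z^a)$ and $y_{i_a}(z^{a+1})$ are equal or are joined by $e_{i_a}$. On the intersection of the events, the triangle inequality thus gives
\[
R(u,v)\le(r+1)\sigma+\sum_iV_{e_i}\le\rho\sigma .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
The function $P$ is homogeneous of degree one, $h_C\le1$ and $\theta\ge1$. Proposition~\ref{prop:basic}(d) gives
\[
\gamma_CZ_C\le\int e^{-P(\V/\theta)}\,d\mu\le\theta^{\omega_0}I ,
\]
which is (a).

For (b), the empty candidate works if $p=0$. Otherwise fix a spanning tree $\tau$, and consider its smallest subtree containing the vertices with $p_x\ne0$. Cut this subtree at those vertices and at its branch points. This gives at most $2k$ edge-disjoint paths. Along each path, $q^\tau$ is constant and equals a sum of external momenta. Discard the paths on which it vanishes. Denote the others by $\pi_j$, with endpoints $u_j,v_j$ and flow $p^{(j)}$, and put $\sigma_j=\lambda/|p^{(j)}|^2$.

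Apply Proposition~\ref{prop:path} to each $\pi_j$ with $\sigma=\sigma_j$, and let $C(\tau)$ be the union of the resulting clamps. It is a candidate. By that proposition and Proposition~\ref{prop:basic}(b), with $\mu_{C(\tau)}$-probability at least $c_0^{2k}$ we have $R(u_j,v_j)\le\rho\sigma_j$ for all $j$. The external momenta are the sum over $j$ of a source $p^{(j)}$ at $u_j$ and an equal sink at $v_j$. Since $\sqrt P$ is a seminorm in the external momenta, on this event
\[
\sqrt P\le\sum_j|p^{(j)}|\sqrt{R(u_j,v_j)}\le2k\sqrt{\rho\lambda}=\sqrt\theta .
\]
Hence $\gamma_{C(\tau)}\ge c_0^{2k}/e\ge c_1$.

Now let $\V$ be arbitrary, and take $\tau$ to be a minimum spanning tree for $\V$. Put $L_j=\sum_{e\in\pi_j}V_e$. The $j$th clamp has $r$ tilts and at most $(r+1)(2r+1)$ pseudo-observations, all on $\pi_j$. Each corresponding $V_e$ or $R(x,y)$ is at most $L_j$. Propositions~\ref{prop:basic}(e) and~\ref{prop:tree} give
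\[
-\log h_{C(\tau)}(\V)\le\frac\lambda{n^2}\sum_j\frac{L_j}{\sigma_j}
=\frac{P_\tau(\V)}{n^2}\le P(\V).\qedhere
\]
\end{proof}

\section{Details of the estimation algorithm}\label{app:alg}

\begin{proof}[Proof of Proposition~\ref{prop:trunc}]
Split the domain into the $n!$ sectors on which the order of the $V_e$ is fixed. On each sector we may use one minimum spanning tree $\tau$. Put $\beta_e=m_e^2+|q_e^\tau|^2$. By Proposition~\ref{prop:tree},
\[
n^{-2}\sum_e\beta_eV_e\le P+\sum_em_e^2V_e\le\sum_e\beta_eV_e .
\]
If all $\beta_e$ vanished, the integrand would be homogeneous on the sector and the integral would diverge. Let $e_*$ be the last edge in the order with $\beta_{e_*}>0$, and write $t_*=t_{e_*}$. Every nonzero $\beta_e$ lies between $2^{-\poly}$ and $2^{\poly}$. Hence, for some $A=2^{\poly}$,
\[
e^{t_*}/A\le P+\sum_em_e^2V_e\le Ae^{t_*}.
\]

As coordinates on the sector, use $t_*$ and the gaps $g_1,\dots,g_{n-1}\ge0$ between consecutive $t_e$. The Jacobian is one, and
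\[
U_\tau^{-d/2}\prod_eV_e^{\nu_e}=\exp\Big(\omega t_*-\sum_j\kappa_jg_j\Big),
\]
where $\omega$ and the $\kappa_j$ are integer multiples of $1/b$ of polynomial size. The integrand in these coordinates lies between
\[
2^{-nd/2}\exp\Big(\omega t_*-Ae^{t_*}-\sum_j\kappa_jg_j\Big)
\quad\text{and}\quad
\exp\Big(\omega t_*-e^{t_*}/A-\sum_j\kappa_jg_j\Big).
\]
The lower function is integrable because $I<\infty$. So $\omega$ and all $\kappa_j$ are positive, and therefore at least $1/b$. The two functions have integrals $2^{-nd/2}\Gamma(\omega)A^{-\omega}/\prod_j\kappa_j$ and $\Gamma(\omega)A^\omega/\prod_j\kappa_j$. Summing over sectors gives the bounds on $I$.

If $\max_e|t_e|\ge B$, then $|t_*|\ge B/n$ or some $g_j\ge B/n$. On each of the regions $\{g_j\ge B/n\}$ and $\{t_*\le-B/n\}$, the upper function has integral at most $2^{\poly}e^{-B/(nb)}$. The same holds on $\{t_*\ge B/n\}$, after multiplying the integrand by $e^{t_*-B/n}\ge1$. Summing over sectors gives the tail bound.

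Finally, choose $B$ polynomial in $N$ and $\log(1/\varepsilon)$ so that the tail is at most $\varepsilon I/4$. Let $\eta$ be the largest power of two below $\varepsilon3^{-B}/(4n)$. The new masses multiply the integrand by $e^{-\eta\sum_eV_e}$. This is at most one everywhere and at least $1-\varepsilon/4$ outside the tail.
\end{proof}

We use the following result of \citet{applegate}; see also \citet{lovasz}. Let $f$ be a convex $B$-Lipschitz function on a box in $\mathbb R^n$ with side lengths in $[1,B]$, and suppose that $f$ can be evaluated to any accuracy in polynomial time. Then two tasks take time polynomial in $n$, $B$, $1/\delta$ and the evaluation cost: estimating $\int e^{-f}$ with relative error $\delta$ and failure probability $\delta$, and sampling within total variation distance $\delta$ of the density proportional to $e^{-f}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
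By Proposition~\ref{prop:trunc}, it suffices to estimate the integral with the modified masses to relative error $\varepsilon/2$. We denote that integral by $I$, and let $\poly$ refer to its input size.

\emph{The subroutines.}
The total mass of $\mu$ is a convergent integral with $p=0$, so Proposition~\ref{prop:trunc} applies to it. Let $C$ be a candidate. By Proposition~\ref{prop:basic}(e), $h_C\ge\exp(-A\sum_eV_e)$ for an integer $A=2^{\poly}$. Applying Proposition~\ref{prop:trunc} with $p=0$ and squared masses $m_e^2+A$ gives $Z_C\ge2^{-\poly}$.

With $\widetilde m_e$ as in \eqref{eq:logdens}, consider the box
\[
-B\le t_e\le\big\lceil\log(B/\widetilde m_e^2)\big\rceil\quad\text{for all }e .
\]
The $h_C\mu$-mass of the region where a lower limit is violated is at most $2^{\poly}e^{-B/(nb)}$, by Proposition~\ref{prop:trunc} and $h_C\le1$. Where an upper limit is violated,
\[
\exp\Big(-\sum_e\widetilde m_e^2V_e\Big)\le e^{-B/2}\exp\Big(-\frac12\sum_em_e^2V_e\Big),
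\]
so the mass of that region is at most $2^{\poly}e^{-B/2}$. Thus, for any $\delta'>0$, some $B$ polynomial in the input size and $\log(1/\delta')$ gives a box of $\mu_C$-probability at least $1-\delta'$.

The side lengths of the box are polynomial. On it, \eqref{eq:logdens} is concave, with partial derivatives bounded in absolute value by $\nu_e+d/2+3B$. The result quoted above therefore lets us estimate $Z_C$ and sample from $\mu_C$, to inverse polynomial accuracy, in polynomial time.

The functions $P$ and $\log h_{C'}$, for all candidates $C'$, are computed by linear algebra. Their derivatives on the box are at most exponentially large, so polynomially many bits of precision suffice. By Hoeffding's inequality, the $\mu_C$-mean of a $[0,1]$-valued function built from them can be estimated to inverse polynomial accuracy in polynomial time. We give each of the at most $3M$ estimates in Algorithm~\ref{alg} failure probability $1/(12M)$.

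\emph{The error.}
Suppose that the screening estimates succeed. Every candidate with $\gamma_C\ge c_1$ is kept, so $H\ge e^{-P}$ everywhere by Proposition~\ref{prop:cover}(b). In particular, $e^{-P}/H$ takes values in $[0,1]$, as the last step requires. Every kept candidate has $\gamma_C\ge c_1/4$, so $Z_C\le4\theta^{\omega_0}I/c_1$ by Proposition~\ref{prop:cover}(a). Moreover,
\[
\sum_{C\text{ kept}}Z_Ca_C=\int\frac{e^{-P}}H\sum_{C\text{ kept}}h_C\,d\mu=I .
\]
With probability at least $3/4$ all estimates succeed, and then
\[
|\widehat I-I|\le3\delta\sum_{C\text{ kept}}Z_C\le\frac{12\,\delta M\theta^{\omega_0}}{c_1}\,I=\frac\varepsilon2\,I .
\]
Since $M=n^{O(kr)}$ and $\theta=O(n^2)$, the total running time is polynomial.
\end{proof}

\section{The hardness reduction}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Given a connected graph $G_0$ with $n_0$ edges and a set $S$ of at least two terminals, it is NP-hard to compute the least number $s_0$ of edges in a tree containing $S$ \citep{garey}.

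Replace each vertex $x$ of $G_0$ by a path with $\deg(x)$ vertices, and attach one original edge to each of them. If $x\in S$, designate one vertex of its path as the terminal. Give the new edges weight $3$ and the original edges weight $6n_0$. The resulting graph $G_1$ has maximum degree three. The new edges have total weight less than $6n_0$, so the least weight $s_1$ of a tree containing the terminals satisfies $s_0=\lfloor s_1/(6n_0)\rfloor$.

Subdivide each edge of weight $\nu_e$ into $\nu_e$ edges, and add external legs until every vertex has degree four. This is a graph of $\phi^4$ theory. Give every edge the squared mass $\eta=2^{-B}$. Along a fixed direction, assign momentum $1$ to all terminals except one, which receives $1-|S|$. All other vertices receive zero.

Edges in series carry the same momentum. By \eqref{eq:mom}, the integral of this graph is therefore $I/\prod_e\Gamma(\nu_e)$, where $I$ is \eqref{eq:I} for $G_1$ with $d=4$ and indices $\nu_e\ge3$. In the rest of the proof, $n$, $\ell$ and $\omega$ refer to $G_1$, and $\poly$ is a polynomial in $n_0$ that does not depend on $B$. We claim that
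\begin{equation}\label{eq:hard}
2^{-\poly}\eta^{s_1-\omega}\le I\le2^{\poly}\eta^{s_1-\omega}.
\end{equation}

For the lower bound, let $\tau_*$ be an optimal tree. Restrict to $V_e\in[1,2]$ for $e\in\tau_*$, and to $V_e\in[1/\eta,2/\eta]$ otherwise. On this region,
\[
P\le2n|S|^2,\qquad U\le2^n(2/\eta)^\ell,\qquad\sum_e\eta V_e\le2n .
\]
Integrating $\prod_eV_e^{\nu_e-1}$ gives $I\ge2^{-\poly}\eta^{2\ell-\sum_e\nu_e+s_1}$, as required.

For the upper bound, let $\tau$ be a spanning tree and $\tau'$ its smallest subtree containing the terminals. Every nonempty proper subset of the terminals has total momentum of norm at least one, so $|q_e^\tau|\ge1$ on $\tau'$. By Proposition~\ref{prop:tree}, the region where $\tau$ is a minimum spanning tree contributes at most
\[
\prod_{e\in\tau'}\Gamma(\nu_e)n^{2\nu_e}\prod_{e\in\tau\setminus\tau'}\Gamma(\nu_e)\eta^{-\nu_e}\prod_{e\notin\tau}\Gamma(\nu_e-2)\eta^{2-\nu_e}
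\le2^{\poly}\eta^{\sum_{e\in\tau'}\nu_e-\omega}.
\]
The weight of $\tau'$ is at least $s_1$, and there are at most $2^n$ spanning trees. This proves \eqref{eq:hard}, and in particular convergence.

It follows that $\log_2I=B(\omega-s_1)$ up to an additive error $\poly$. The input size is $N\le B\cdot\poly$. Taking $B$ to be a sufficiently large power of $n_0+1$, depending on $\zeta$, ensures that $N^{1-\zeta}+\poly<B/2$. An approximation within a factor $2^{N^{1-\zeta}}$ then determines $s_1$, and hence $s_0$.
\end{proof}

\end{document}
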